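\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{\bf Remark}
\newtheorem{example}[thm]{\bf Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bG}{\mathbf G}
\newcommand{\bP}{\mathbf P}
\newcommand{\bT}{\mathbf T}
\newcommand{\frg}{\mathfrak g}
\newcommand{\frx}{\mathfrak x}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
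\newcommand{\cS}{\mathcal S}
\newcommand{\vF}{\check{\mathcal F}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\uExt}{\underline{\mathrm{Ext}}}

\begin{document}

\title{Coherent cohomology of $p$-adic period domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the cohomology of a homogeneous vector bundle on a basic $p$-adic period domain is dual, in each degree, to an admissible locally analytic representation. Under a mild condition on $p$ these representations have finite length, and we determine their Jordan--H\"older factors with multiplicities. The main tool is a Bernstein--Sato type recurrence in the enveloping algebra, which extends a comparison of completions due to Strauch and Wu.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Fix a prime $p$ and a finite extension $F$ of $\Q_p$. This paper describes the locally analytic representations carried by the coherent cohomology of basic $p$-adic period domains. Throughout, $\bG$ is a connected reductive group over $F$, not necessarily split, $G=\bG(F)$, and $E$ is a sufficiently large finite extension of $F$.

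\subsection{Motivation}
Let $V$ be the irreducible representation of $\bG_E$ of highest weight $\mu$, and let $X\subset\bbP(V)$ be the closed orbit, a flag variety. A cocharacter $\lambda$ \emph{destabilizes} a point $x$ if the line $x$ lies in the sum $V^{\lambda>0}$ of the positive weight spaces of $\lambda$. The \emph{period domain}
\[\Omega\subset X^{\an}\]
is the open subspace of points that are not destabilized by any $F$-rational cocharacter of $\bG^{\der}$. Spaces of this kind were studied by van der Put--Voskuil \cite{PV}. By a theorem of Totaro \cite{Tot}, they include all the non-empty weakly admissible loci of Rapoport--Zink \cite{RZ} for basic $b$, with $\bG=J_b$. The standard representation of $\mathrm{GL}_n$ gives Drinfeld's space.

The compactly supported \'etale cohomology of $\Omega$ was computed by Orlik \cite{Or05}, see also \cite{DOR}, and with $p$-adic coefficients by Colmez--Dospinescu--Hauseux--Nizio\l{} \cite{CDHN}. We consider the corresponding problem for coherent cohomology: to determine the $G$-representations $H^i(\Omega,\cE)$, where $\cE$ is a homogeneous vector bundle on $X$. Over the real numbers, this is the problem that led to Schmid's realization of the discrete series.

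For Drinfeld's space the answer is known. It was found by Morita in dimension one, by Schneider--Teitelbaum for the canonical bundle \cite{STb}, and by Orlik for all $\cE$ \cite{Or08}. The functors $\cF_P^G$ of Orlik--Strauch \cite{OS} grew out of this work. Recent progress concerns the coverings of Drinfeld's space \cite{DLB,AW}, equal characteristic \cite{Lin}, and duality \cite{LSW}. For other period domains, the only work we know is Spenke's thesis \cite{Spe}, which studies line bundles of dominant weight on complete flag varieties of split groups by means of the functors $\cF_P^G$.

Drinfeld's space is Stein, and its boundary is made of linear subspaces, along which local cohomology is given by explicit Laurent series. In general $\Omega$ has higher cohomology and its boundary is made of singular Schubert varieties. It is then not even clear that $H^i(\Omega,\cE)$ is Hausdorff.

\subsection{Admissibility}
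Let $\Delta$ be the set of relative simple roots and $(\omega_\alpha)_{\alpha\in\Delta}$ the dual basis of rational cocharacters of $\bG^{\der}$. For $I\subset\Delta$ let $P_I$ be the standard parabolic subgroup, so that $P_\Delta=G$. Put
\[Y^\alpha=X\cap\bbP(V^{\omega_\alpha>0}),\qquad Y_I=\bigcap_{\alpha\notin I}Y^\alpha,\qquad Y_\Delta=X.\]
Then $Y_I$ is a union of Schubert varieties and is stable under $P_I$. The algebraic local cohomology groups $H^b_{Y_I}(X,\cE)$ lie in the parabolic BGG category $\cO_I$. For $M\in\cO_I$ let
\[\vF_I(M)=D(G)\otimes_{D(\frg,P_I)}M.\]
This is the dual of the Orlik--Strauch representation $\cF_{P_I}^G(M)$.

\begin{thm}[\S\ref{ssadm}]\label{thmA}
For every homogeneous vector bundle $\cE$ on $X$ and every $i$, the space $H^i(\Omega,\cE)$ is Hausdorff, and it is a coadmissible $D(G)$-module with its canonical topology. There is a spectral sequence of coadmissible $D(G)$-modules
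\[E_1^{-a,b}=\bigoplus_{|\Delta\setminus I|=a}\vF_I\bigl(H^b_{Y_I}(X,\cE)\bigr)\ \Longrightarrow\ H^{b-a}(\Omega,\cE).\]
\end{thm}

Thus the strong dual $H^i(\Omega,\cE)'$ is an admissible locally analytic representation of $G$.

\subsection{Jordan--H\"older factors}
To speak of irreducible constituents we use the irreducibility theorem of \cite{OS}, and so we inherit its hypothesis. It is empty for groups of type $A$, $D$ or $E$.
\begin{itemize}
\item[(H)] If the absolute root system of $\bG$ has a factor of type $B$, $C$ or $F_4$, then $p>2$. If it has a factor of type $G_2$, then $p>3$.
\end{itemize}
For a simple object $L$ of $\cO_\emptyset$, let $I(L)$ be the largest $I$ with $L\in\cO_I$. For $J\subset I(L)$ put
\[\cF(L,J)=\cF^G_{P_{I(L)}}\bigl(L,v_J^{I(L)}\bigr),\]
where $v_J^I$ is the smooth generalized Steinberg representation of the Levi factor of $P_I$ attached to $J$. On the geometric side, $X$ is partitioned into the locally closed unions of Bruhat cells
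\[X_J=Y_J\setminus\bigcup_{\alpha\in J}Y^\alpha\qquad(J\subset\Delta).\]

\begin{thm}[\S\ref{ssmult}]\label{thmB}
Assume \textup{(H)}. Then $H^i(\Omega,\cE)'$ has finite length, and all its Jordan--H\"older factors are of the form $\cF(L,J)$. For every simple $L\in\cO_\emptyset$ and every $J\subset I(L)$,
\[\bigl[H^i(\Omega,\cE)':\cF(L,J)\bigr]=\bigl[H^{\,i+|\Delta\setminus J|}_{X_J}(X,\cE):L\bigr].\]
\end{thm}

The right-hand side is purely algebraic, and the formula holds in each degree separately. It has the following consequences.

\begin{cor}[Propositions \ref{propBWB}, \ref{propcd} and \ref{propGamma}]
Assume \textup{(H)}.
\begin{enumerate}
\item Let $\cE$ be irreducible. If $H^c(X,\cE)\neq0$, then $\bigoplus_iH^i(\Omega,\cE)'$ has exactly one locally algebraic constituent. It is $H^c(X,\cE)'\otimes v_J^\Delta$ for an explicit $J$, and it occurs in degree $c-|\Delta\setminus J|$. If $H^*(X,\cE)=0$, there is none.
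\item Suppose that $\langle\mu,\omega_\alpha\rangle>0$ for all $\alpha\in\Delta$. The largest degree in which a homogeneous bundle has cohomology on $\Omega$ is $\dim X-|\Delta|$.
\item If $\bG$ is split and $\Gamma\subset G$ is discrete and cocompact, then all the groups $H^a(\Gamma,H^i(\Omega,\cE))$ are finite-dimensional.
\end{enumerate}
\end{cor}

\begin{rem}
We do not determine the extensions between the constituents. We also do not treat period domains for non-basic $b$, where the algebraic group $J_b$ need not act transitively on the flag variety.
\end{rem}

\subsection{Construction and proof}
The idea comes from the work of Strauch--Wu on Bernstein--Zelevinsky duality. The central step there \cite[Prop.~1.10, \S4]{SW} compares two completions of a dual Verma module: the one defined by the enveloping algebra, and the space of entire functions on the big cell. Following Bitoun--Bode \cite{BB}, they use a $b$-function to produce sections with high order poles by applying differential operators. The denominators are under control because the roots of the $b$-function are algebraic numbers.

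We need this comparison for other affine open subsets and for bundles of any weight. We call a Banach space on which $\frg$ acts by bounded operators a \emph{Banach $\frg$-module}.

\begin{prop}[Proposition \ref{propestimate}]\label{propintro}
Let $U\subset X$ be affine and open, and suppose that $U$ and $\cE$ are defined over $\Q$. Every $\frg$-equivariant map from $\cE(U)$ to a Banach $\frg$-module extends continuously to $\cE(U^{\an})$.
\end{prop}

The proof in \cite{SW} is local on $X$ and uses Beilinson--Bernstein localization for completed enveloping algebras. We instead find a single recurrence with coefficients in $U(\frg)$ for the powers of a generic function on $U$. No localization theorem is needed, and hence no condition on the weight.

Proposition \ref{propintro} identifies $D(K)\otimes_{U(\frg)}\cE(U)$, for $K\subset G$ compact open, with a space of analytic sections on the $K$-translates of $U$. A \v Cech argument then computes the cohomology with supports in a compact family of translates of any Schubert variety, whatever its singularities (Proposition \ref{propparabolic}). As in \cite{Or08}, these groups are assembled by Orlik's fundamental complex, and this gives Theorem \ref{thmA}. For Theorem \ref{thmB} we do not compute the differentials of the spectral sequence. We show that, as far as the factor $\cF(L,J)$ is concerned, the fundamental complex can be replaced by a single sheaf attached to $X_J$.

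\begin{rem}
Coadmissibility of local cohomology sheaves as $\widehat{\cD}$-modules is proved in \cite{ABW}. A description of the functors $\cF_P^G$ by equivariant $\cD$-modules is given in \cite{AS}. These results are close in spirit to \S\ref{secfamilies}, but we do not use them.
\end{rem}

\subsection{Overview}
The comparison of completions is proved in \S\ref{seccompletions}. In \S\ref{secfamilies} we apply it to families of Schubert varieties. The two main theorems are proved in \S\ref{secperiod}. The corollary and two examples are in \S\ref{secapplications}.

\subsection{Notation and convention}
Let $\bA\subset\bP_\emptyset$ be a maximal split torus and a minimal parabolic subgroup of $\bG$. We take $E$ so large that there are a split maximal torus and a Borel subgroup with $\bA_E\subset\bT\subset\bB\subset\bP_{\emptyset,E}$. Let $W$ be the Weyl group of $\bT$, let $\rho$ be the half sum of the positive roots, and put $\frg=\mathrm{Lie}(\bG_E)$. For $\nu\in W\mu$, the Bruhat cell $C_\nu\subset X$ is the $\bB$-orbit of the line of weight $\nu$.

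We fix a split $\Q$-form of $(\bG_E,\bB,\bT)$, with Lie algebra $\frg_\Q$. The words ``defined over $\Q$'' refer to this form, which is unrelated to the $F$-structure of $\bG$. The variety $X$, its Bruhat cells and the irreducible homogeneous bundles are defined over $\Q$. Every homogeneous bundle is a successive extension of irreducible ones. Analytic spaces are adic spaces over $E$, and $|p|=p^{-1}$.

The category $\cO_I$ consists of the finitely generated $U(\frg)$-modules with a compatible algebraic action of $\bP_{I,E}$. Its objects have finite length. We write $C^\infty$ for locally constant functions, with values in $\Q$ unless stated otherwise. For $J\subset I$,
\[v_J^I=C^\infty(P_I/P_J,E)\Big/\sum_{J\subsetneq J'\subset I}C^\infty(P_I/P_{J'},E).\]

Fix a compact open subgroup $K\subset G$ with $G=KP_\emptyset$. We write $D(-)$ for the algebra of $E$-valued locally $F$-analytic distributions, and $D(\frg,P)$ for the subalgebra generated by $U(\frg)$ and $D(P)$. We use the following facts from \cite{STa,ST03}. The algebra $D(K)=\varprojlim_rD_r(K)$ is Fr\'echet--Stein, and $E[K]$ is dense in it. Locally analytic Banach representations of $K$ are separately continuous $D(K)$-modules. Finitely presented modules are coadmissible. Homomorphisms of coadmissible modules are continuous and strict, with coadmissible kernel and cokernel.

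\section{Comparison of completions}\label{seccompletions}
In this section we prove Proposition \ref{propintro} and restate it in terms of the distribution algebra (Corollary \ref{coraffine}).

\subsection{A recurrence in the enveloping algebra}
We start with a standard finiteness property.

\begin{lemma}\label{lemfg}
Let $\Bbbk$ be a field of characteristic zero, $\cE$ a homogeneous bundle on $X_\Bbbk$, and $\cN$ a coherent $\cD_{X_\Bbbk}$-module. Then $\Gamma(X_\Bbbk,\cE\otimes_{\cO}\cN)$ is finitely generated over $U(\frg_\Bbbk)$.
\end{lemma}
\begin{proof}
A good filtration of $\cN$ induces an exhaustive filtration of the space of sections. Its graded module is a $\mathrm{Sym}(\frg_\Bbbk)$-submodule of $\Gamma(T^*X_\Bbbk,\cE\otimes\mathrm{gr}\,\cN)$. Since $X$ is homogeneous, $T^*X_\Bbbk$ is closed in $X_\Bbbk\times\frg_\Bbbk^*$, hence proper over $\frg_\Bbbk^*$. So the graded module is finitely generated.
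\end{proof}

The direct image of an algebraic integrable connection under an affine open immersion is holonomic, hence coherent \cite[Thm.~3.2.3]{HTT}. In particular $\cE(U)$ is finitely generated over $U(\frg)$ for every affine open $U\subset X$.

Now let $U$ and $\cE$ be defined over $\Q$, and put $M_\Q=\cE(U_\Q)$. Choose generators $f_1,\dots,f_e$ of the $\Q$-algebra $\cO(U_\Q)$. Let $t=(t_1,\dots,t_e)$ be indeterminates and put
\[f=1+t_1f_1+\dots+t_ef_e.\]
The next lemma is a global form of Bernstein's argument for the existence of $b$-functions.

\begin{lemma}\label{lemrecurrence}
Let $m\in M_\Q$. There exist $N\geq1$, a non-zero $b\in\Z[s,t]$ and $u_0,\dots,u_{N-1}\in U(\frg_\Q)[s,t]$ such that, for all integers $n\geq0$,
\begin{equation}\label{eqrecurrence}
b(n,t)\,f^{n+N}m=\sum_{i=0}^{N-1}u_i(n,t)\bigl(f^{n+i}m\bigr)\quad\text{in }M_\Q[t].
\end{equation}
\end{lemma}
\begin{proof}
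Let $\Bbbk=\Q(s,t)$. On the affine open subset $\{f\neq0\}$ of $U_\Bbbk$, consider the rank one connection with basis $f^s$ and $\nabla f^s=s\frac{df}{f}f^s$. Apply Lemma \ref{lemfg} to its direct image on $X_\Bbbk$. It shows that $M_\Bbbk[1/f]f^s$ is a noetherian $U(\frg_\Bbbk)$-module. Hence, for some $N\geq 1$, the element $f^Nm\,f^s$ lies in the submodule generated by the $f^im\,f^s$ with $0\leq i<N$.

Clearing denominators gives an identity in $M_\Q[s,t][1/f]f^s$. The specialization $s\mapsto n$, $f^s\mapsto f^n$ commutes with $\frg_\Q$, so we get (\ref{eqrecurrence}) in $M_\Q[t][1/f]$. Since $M_\Q[t]$ has no $f$-torsion, it holds in $M_\Q[t]$.
\end{proof}

\subsection{The estimate}
The denominators are controlled by the fact that algebraic numbers are not $p$-adic Liouville numbers, as in Clark's theorem \cite{Cla}. We need the following form of it. Let $v$ be the valuation with $v(p)=1$.

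\begin{lemma}\label{lemliouville}
Let $b_0\in\Z[s]$ have no integer root $\geq n_0$, where $n_0\geq0$. Then $\sum_{n_0\leq j<n}v(b_0(j))=O(n)$.
\end{lemma}
\begin{proof}
For $n_0\leq j<n$, the non-zero integer $b_0(j)$ has size $n^{O(1)}$, so $v(b_0(j))=O(\log n)$. For each root $a\in\overline{\Q}_p$ of $b_0$, the numbers $v(j-a)$ are bounded below. Hence they are all at most $c\log n$ for some constant $c$. For an integer $l\geq0$, the integers $j$ with $v(j-a)>l$ lie in a single class modulo $p^{l+1}$. Therefore
\[\sum_{n_0\leq j<n}v(j-a)\leq\sum_{0\leq l\leq c\log n}\Bigl(\frac n{p^{l+1}}+1\Bigr)=O(n).\]
Now sum over the roots.
\end{proof}

The affinoids $U_k=\{|f_1|,\dots,|f_e|\leq p^k\}$ exhaust $U^{\an}$. Each $\cE(U_k)$ is a Banach $\frg$-module, and $\cE(U)$ has dense image in it.

\begin{prop}\label{propestimate}
Let $U$ and $\cE$ be defined over $\Q$, and let $\phi:\cE(U)\to B$ be a $\frg$-equivariant map to a Banach $\frg$-module. For $k$ large, $\phi$ factors through a continuous map $\cE(U_k)\to B$.
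\end{prop}
\begin{proof}
Give $B[t]$ and $E[t]$ their Gauss norms. Then $\|cy\|=|c|\,\|y\|$ for $c\in E[t]$ and $y\in B[t]$. Indeed, let $t^\beta$ and $t^\gamma$ be the lexicographically first monomials at which $c$ and $y$ attain their norms. In the coefficient of $t^{\beta+\gamma}$ in $cy$, the term $c_\beta y_\gamma$ is strictly larger than all others.

Let $m\in M_\Q$ and take $N,b,u_i$ as in Lemma \ref{lemrecurrence}. Let $b_0\in\Z[s]$ be a non-zero coefficient of $b$, viewed as a polynomial in $t$. Then $|b(n,t)|\geq|b_0(n)|$. The operators $u_i(n,t)$ on $B[t]$ have norm at most some $c_1\geq1$ independent of $n$, since $|n|\leq1$. Put
\[a_n=\max_{0\leq i<N}\|\phi(f^{n+i}m)\|.\]
By (\ref{eqrecurrence}), $a_{n+1}\leq c_1|b_0(n)|^{-1}a_n$ for $n$ large. Lemma \ref{lemliouville} gives $a_n\leq c_2^{\,n+1}$ for some $c_2$ and all $n$.

Let $\beta$ be a multi-index of total degree $n$. The coefficient of $t^\beta$ in $f^n$ is $\frac{n!}{\beta!}f_1^{\beta_1}\cdots f_e^{\beta_e}$, and $|n!/\beta!|\geq|n!|\geq p^{-n}$. Thus
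\begin{equation}\label{eqmonomial}
\|\phi(f_1^{\beta_1}\cdots f_e^{\beta_e}m)\|\leq c_2\,(pc_2)^{n}.
\end{equation}

Apply this to generators $m_1,\dots,m_l$ of $M_\Q$ over $\cO(U_\Q)$. They give a surjection $E[z_1,\dots,z_e]^l\to\cE(U)$, where $z_j$ acts by $f_j$. Let $R$ be its kernel. By (\ref{eqmonomial}), the composite with $\phi$ extends continuously to $E\langle p^kz_1,\dots,p^kz_e\rangle^l$ for $k$ large. The extension kills the closure of $R$, and the quotient by this closure is $\cE(U_k)$.
\end{proof}

\subsection{Modules over the distribution algebra}
On a Banach $\frg$-module, any sufficiently small open subgroup of $K$ acts analytically by $\exp(\frx)\mapsto\sum\frx^n/n!$. Continuous $\frg$-maps commute with these actions. On a Banach $D_r(K)$-module this action agrees near $1$ with the given one, because $\delta_{\exp\frx}=\sum\frx^n/n!$ in $D_r(K)$ for small $\frx$.

Let $M$ be a finitely generated $U(\frg)$-module. A \emph{system of completions} of $M$ is a projective system $(M_k)_{k\geq1}$ of Banach $\frg$-modules, with compatible $\frg$-maps $M\to M_k$ of dense image. We call it \emph{cofinal} if every $\frg$-map from $M$ to a Banach $\frg$-module factors continuously through some $M_k$.

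Choose open subgroups $K\supset H_1\supset H_2\supset\cdots$ with trivial intersection, such that $H_k$ acts on $M_k$ by the exponential series. The space
\[\cM=\varprojlim_k\,E[K]\otimes_{E[H_k]}M_k\]
is a limit of locally analytic Banach representations, with transition maps of dense image. So it is a Fr\'echet $D(K)$-module. The map $m\mapsto(1\otimes m)_k$ induces a continuous homomorphism
\begin{equation}\label{eqalpha}
D(K)\otimes_{U(\frg)}M\longrightarrow\cM,
\end{equation}
whose source is finitely presented. The next lemma is in the spirit of Ardakov's description of $D(K)$ as a completed skew group algebra \cite{Ard}.

\begin{lemma}\label{leminduction}
\begin{enumerate}
\item If $(M_k)$ is cofinal, then \textup{(\ref{eqalpha})} is a topological isomorphism.
\item The functor $D(K)\otimes_{U(\frg)}-$ is exact on finitely generated modules.
\end{enumerate}
\end{lemma}
\begin{proof}
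(1) The source is the limit of the Banach modules $N_r=D_r(K)\otimes_{U(\frg)}M$. Fix $r$. For $k$ large, $M\to N_r$ factors through a continuous map $M_k\to N_r$, which commutes with $\frg$ by density. After increasing $k$, it commutes with $H_k$. We obtain a continuous $K$-equivariant map $\cM\to N_r$ sending $g\otimes m$ to $\delta_g\otimes m$. The image of $E[K]\otimes_EM$ is dense on both sides of (\ref{eqalpha}). Hence these maps are compatible as $r$ varies, and their limit is inverse to (\ref{eqalpha}).

(2) Let $\frg^\circ\subset\frg$ be a Lie lattice. Let $\widehat U_k$ be the $p$-adic completion of the noetherian ring $U(p^k\frg^\circ)$, with $p$ inverted. It is flat over $U(\frg)$. The system $M_k=\widehat U_k\otimes_{U(\frg)}M$ is cofinal, since $p^k\frg^\circ$ acts on a given Banach $\frg$-module by operators of norm at most $1$ for $k$ large. This system is exact in $M$, and the $H_k$ can be chosen independently of $M$. The claim follows from (1) and the topological Mittag-Leffler theorem.
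\end{proof}

An affinoid in $X^{\an}$ is stable under a small affinoid subgroup of $\bG^{\an}$. So in the next statement we can choose $H_k$ to stabilize $U_k$, in such a way that its geometric action on $\cE(U_k)$ is the exponential one. We identify $g\otimes m$ with $gm\in\cE(gU_k)$.

\begin{cor}\label{coraffine}
Let $U\subset X$ be an affine open subset defined over $\Q$, and let $\cE$ be any homogeneous bundle. Then
\[D(K)\otimes_{U(\frg)}\cE(U)\ \xrightarrow{\ \sim\ }\ \varprojlim_k\bigoplus_{g\in K/H_k}\cE(gU_k).\]
The transition maps restrict sections and sum over the fibres of $K/H_{k+1}\to K/H_k$.
\end{cor}
\begin{proof}
If $\cE$ is irreducible, combine Proposition \ref{propestimate} and Lemma \ref{leminduction}(1). Both sides are exact in $\cE$, by Lemma \ref{leminduction}(2) and Mittag-Leffler. The general case follows from the five lemma and the open mapping theorem.
\end{proof}

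\section{Families of Schubert varieties}\label{secfamilies}
In this section we realize the modules $\vF_I(H^b_Z(X,\cE))$ as Ext groups of sheaves on $X^{\an}$ (Proposition \ref{propparabolic}). Fix a homogeneous bundle $\cE$.

\subsection{Topologies on Ext groups}
We use condensed vector spaces to keep track of topologies. A condensed $E$-vector space is a contravariant functor from extremally disconnected sets to $E$-vector spaces that takes finite disjoint unions to products. Exactness is tested on each such set $S$.

A Fr\'echet space $N$ defines the functor $S\mapsto C(S,N)$ of continuous maps. This embedding is fully faithful \cite[Prop.~1.7]{Sch19}. It preserves short exact sequences, because $C(S,N)=C(S,E)\widehat\otimes N$ and $C(S,E)$ has an orthonormal basis.

Let $\cE_S$ be the sheaf on $X^{\an}$ whose value on an affinoid $O$ is $C(S,\cE(O))$. By Tate's theorem and the exactness just noted, it has no higher cohomology on affinoids. For a bounded complex $\cS$ of sheaves of $\Q$-vector spaces on $X^{\an}$, define a condensed $E$-vector space by
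\[\uExt^i(\cS,\cE)(S)=\mathrm{Ext}^i(\cS,\cE_S).\]
If $\cS$ is equivariant for a subgroup of $G$, this subgroup acts on $\uExt^i(\cS,\cE)$ as an abstract group.

For a locally closed subset $O$ of $X^{\an}$, we write $\Q_O$ for the extension by zero of the constant sheaf. If $O$ is open, then $\uExt^i(\Q_O,\cE)(S)=H^i(C(S,\check C^\bullet))$. Here $\check C^\bullet$ is the \v Cech complex of $\cE$ for a countable affinoid cover of $O$. It is a complex of Fr\'echet spaces, and it defines the topology of $H^i(O,\cE)$.

\begin{lemma}\label{lemfunctional}
\begin{enumerate}
\item Let $C^\bullet$ be a complex of Fr\'echet spaces. Suppose that $H^i(C(S,C^\bullet))\to\prod_{s\in S}H^i(C^\bullet)$ is injective for all extremally disconnected $S$. Then $H^i(C^\bullet)$ is Hausdorff, and $H^i(C(S,C^\bullet))=C(S,H^i(C^\bullet))$.
\item Let $N$ be a Fr\'echet space with a separately continuous action of $D(K)$. Suppose that $N$ has a finite filtration by submodules with coadmissible quotients. Then $N$ is coadmissible, and its topology is the canonical one.
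\end{enumerate}
\end{lemma}
\begin{proof}
(1) A null sequence of coboundaries extends by zero to a continuous map on the Stone--\v Cech compactification of $\mathbb N$. All values of this map are coboundaries, so by assumption the sequence lifts to a bounded sequence in $C^{i-1}$. A null sequence in a metrizable space stays null after multiplication by suitable scalars tending to infinity. Hence it even lifts to a null sequence. Every element in the closure of the coboundaries is the sum of a null sequence of coboundaries, so it is a coboundary. The last assertion follows from the exactness of $C(S,-)$.

(2) The rings $D_r(K)$ are flat over $D(K)$, and $\varprojlim^1_r$ vanishes on the system attached to a coadmissible module \cite[\S3]{ST03}. So $D_r(K)\otimes N$ is finitely generated, and $N=\varprojlim_rD_r(K)\otimes N$ by the five lemma.

The action is jointly continuous, as both spaces are Fr\'echet. Given a continuous seminorm $q$ on $N$, the seminorm $\tilde q(y)=\sup_{\delta\neq0}q(\delta y)/\|\delta\|_r$ is therefore continuous for a suitable $r$, and it dominates $q$. The completion for $\tilde q$ is a Banach $D_r(K)$-module, so the map to it from $N$ is continuous for the canonical topology. We conclude by the open mapping theorem.
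\end{proof}

\subsection{Translates of a subvariety}
For a locally closed subvariety $Z\subset X$ and $x\in X^{\an}$, put
\[K(Z,x)=\{g\in K: x\in gZ^{\an}\}.\]
Let $U\subset X$ be open. Since affinoids have open stabilizers, $\{(g,x):x\in gU^{\an}\}$ is open in $K\times X^{\an}$. So the constant sheaf $C^\infty(K)$ on $X^{\an}$ has a subsheaf $\cS_U$ with stalks $C_c^\infty(K(U,x))$.

For general $Z$, put $U'=X\setminus\overline Z$ and $U=U'\cup Z$, and define $\cS_Z=\cS_U/\cS_{U'}$. Its stalks are
\[\cS_{Z,x}=C_c^\infty(K(Z,x)).\]
Left translation makes $\cS_Z$ a $K$-equivariant sheaf. Evaluation at $1\in K$ is a morphism $\cS_Z\to\Q_{Z^{\an}}$. Together with analytification, it gives a map
\[\iota:H^i_Z(X,\cE)\longrightarrow\mathrm{Ext}^i(\Q_{Z^{\an}},\cE)\longrightarrow\mathrm{Ext}^i(\cS_Z,\cE).\]

\begin{prop}\label{proptranslates}
Let $Z$ be defined over $\Q$. Then $H^i_Z(X,\cE)$ is finitely generated over $U(\frg)$, and there is a $K$-equivariant isomorphism of condensed spaces
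\[D(K)\otimes_{U(\frg)}H^i_Z(X,\cE)\simeq\uExt^i(\cS_Z,\cE)\]
sending $1\otimes m$ to $\iota(m)$.
\end{prop}
\begin{proof}
First let $Z=U$ be affine and open. The characteristic function of $gH_k$ is a section of $\cS_U$ over $gU_k$. These sections give
\[\cS_U=\varinjlim_k\bigoplus_{g\in K/H_k}\Q_{gU_k}.\]
Indeed, for $k$ large, a given function in $C_c^\infty(K(U,x))$ is right $H_k$-invariant and is supported in $\{g:x\in gU_k\}$. It follows that
\[R\mathrm{Hom}(\cS_U,\cE_S)=R\varprojlim_k\,C\Bigl(S,\bigoplus_{g\in K/H_k}\cE(gU_k)\Bigr).\]
The transition maps are those of Corollary \ref{coraffine}, and they have dense image. So this complex is $C(S,D(K)\otimes_{U(\frg)}\cE(U))$, placed in degree $0$. Evaluation at $1$ corresponds to $m\mapsto1\otimes m$.

In general, choose a finite affine cover $(U^j)$ of $U$, defined over $\Q$, which contains a cover of $U'$. The alternating complex
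\[\cdots\to\bigoplus_{j<j'}\cS_{U^j\cap U^{j'}}\to\bigoplus_j\cS_{U^j}\]
resolves $\cS_U$. This can be checked on stalks, where it holds because $\Gamma_c$ is exact on sheaves on a locally profinite set. The quotient by the corresponding complex for $U'$ resolves $\cS_Z$.

By the affine case, $\uExt^\bullet(\cS_Z,\cE)$ is computed by $D(K)\otimes_{U(\frg)}C^\bullet$, where $C^\bullet$ is the algebraic \v Cech complex of $\cE$ for the pair $(U,U')$. The terms of $C^\bullet$ are finitely generated over $U(\frg)$, and its cohomology is $H^\bullet_Z(X,\cE)$. The result follows from Lemma \ref{leminduction}(2) and the strictness of complexes of coadmissible modules.
\end{proof}

\subsection{Descent to $G/P$}
Let $Z\subset X$ be locally closed and stable under $\bP_{I,E}$. It is a union of Bruhat cells, so it is defined over $\Q$. The group $\bP_{I,E}$ acts algebraically on $H^i_Z(X,\cE)$, compatibly with $\frg$ \cite[\S11]{Kem}. Hence $H^i_Z(X,\cE)\in\cO_I$.

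The group $P_0=P_I\cap K$ acts on $\cS_Z$ by right translation. Let $\cS(I,Z)$ be the subsheaf of invariants. Since $K/P_0=G/P_I$, it is a $G$-equivariant subquotient of the constant sheaf $C^\infty(G/P_I)$, with stalks
\[\cS(I,Z)_x=C_c^\infty\bigl(\{gP_I\in G/P_I:x\in gZ^{\an}\}\bigr).\]

\begin{prop}\label{propparabolic}
The module $\vF_I(H^i_Z(X,\cE))$ is coadmissible, and there is a $G$-equivariant isomorphism of condensed spaces
\[\vF_I\bigl(H^i_Z(X,\cE)\bigr)\simeq\uExt^i(\cS(I,Z),\cE).\]
The inclusion $\cS(I,Z)\subset\cS(\emptyset,Z)$ induces the natural surjection $\vF_\emptyset\to\vF_I$.
\end{prop}
\begin{proof}
Put $M=H^i_Z(X,\cE)$ and $N=D(K)\otimes_{U(\frg)}M=\uExt^i(\cS_Z,\cE)$. For $h\in P_0$ let $r_h$ be right translation on $\cS_Z$. The composite of $r_h$ with evaluation at $1$ is evaluation at $h$. Therefore $r_h^*\iota(m)=h\,\iota(h^{-1}m)$. Since $r_h^*$ is continuous and commutes with $K$, we get
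\begin{equation}\label{eqright}
r_h^*(\delta\otimes m)=\delta\delta_h\otimes h^{-1}m\qquad(\delta\in D(K)).
\end{equation}

Let $\epsilon$ be the averaging projector of $\cS_Z$ onto $\cS(I,Z)$, and let $h_1,\dots,h_l$ generate $P_0$ topologically. We claim that $1-\epsilon=\sum_ja_j(r_{h_j}-1)$ for some endomorphisms $a_j$ of $\cS_Z$. The sheaf $\cS_Z$ is the direct sum of its isotypic parts for the irreducible smooth $\Q$-representations $\tau$ of $P_0$. On the $\tau$-part, $\Q[P_0]$ acts through a simple algebra. If $\tau$ is non-trivial, the $h_j-1$ generate this algebra as a left ideal, because the quotient by that ideal is $\tau$-isotypic and generated by an invariant vector. This defines the $a_j$ on each part and proves the claim.

It follows that $\uExt^i(\cS(I,Z),\cE)=N/N_0$, where
\[N_0=(1-\epsilon^*)N=\sum_{h\in P_0}(r_h^*-1)N.\]
The submodule $N_0$ is closed, being the image of a continuous idempotent. By (\ref{eqright}) it is generated by the elements $\delta_h\otimes m-1\otimes hm$. Each $m$ lies in a finite-dimensional representation of $P_0$, and $E[P_0]$ is dense in $D(P_0)$. So $N_0$ contains $\delta\otimes m-1\otimes\delta m$ for all $\delta\in D(P_0)$. Thus
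\[N/N_0=D(K)\otimes_{D(\frg,P_0)}M=\vF_I(M),\]
where the second equality comes from $G=KP_I$.

This identification is $K$-equivariant. On both sides the map from $M$ is $P_I$-equivariant, and the $K$-translates of its image span a dense subspace. Using $G=KP_I$ again, we see that it is $G$-equivariant. The last assertion holds because both modules have been identified with quotients of $N$.
\end{proof}

\section{Cohomology of period domains}\label{secperiod}
We now prove Theorems \ref{thmA} and \ref{thmB}.

\subsection{The fundamental complex}
For $I\subset I'$, pulling back along $G/P_I\to G/P_{I'}$ and restricting gives a map $\cS(I',Y_{I'})\to\cS(I,Y_I)$. With the signs given by an ordering of $\Delta$, we obtain a $G$-equivariant complex $\cC$ with
\[\cC^a=\bigoplus_{|\Delta\setminus I|=a}\cS(I,Y_I),\qquad\cC^0=\Q_{X^{\an}}.\]
The following result is due to Orlik \cite[\S3]{Or05}, see also \cite{DOR,CDHN}. We include a proof for our setting.

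\begin{prop}\label{propfundamental}
The natural map $\Q_\Omega\to\cC$ is a quasi-isomorphism.
\end{prop}
\begin{proof}
Fix $x\in X^{\an}$. Let $\lambda$ be a real cocharacter of a maximal split torus of $\bG^{\der}$, and let $s_x(\lambda)$ be the least $\lambda$-weight occurring in a vector spanning $x$. So $\lambda$ destabilizes $x$ exactly when $s_x(\lambda)>0$. On the cocharacter space of each torus, $s_x$ is a minimum of linear forms, hence concave. It is linear on each closed Weyl chamber: if $g^{-1}x\in C_\nu$ and $\lambda$ is dominant, then $s_x(g\lambda g^{-1})=\langle\nu,\lambda\rangle$.

View the cosets $gP_I$, for $I\neq\Delta$, as the simplices of the spherical building of $G$. Let $\Sigma$ be the full subcomplex on the vertices where $s_x>0$. Its simplices are the $gP_I$ with $x\in gY_I^{\an}$. Let $\Sigma_a$ be the profinite set of those with $a$ vertices, $\Sigma_0$ being a point. Then $\cC_x=C^\infty(\Sigma_\bullet)$. By linearity on chambers, $\Sigma$ is empty if and only if $x\in\Omega$. It remains to show that $\cC_x$ is exact when $\Sigma$ has a vertex $o$.

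For a simplex $\sigma$ of $\Sigma$, let $A(\sigma)$ be the intersection of the apartments containing $o$ and $\sigma$. The cone over $A(\sigma)$ is convex, and so is its non-empty subset $\{s_x>0\}$. Shrinking to zero the coordinates of the vertices with $s_x\leq0$ retracts this subset onto the punctured cone over $A(\sigma)\cap\Sigma$. Hence $A(\sigma)\cap\Sigma$ is contractible.

These complexes increase with $\sigma$. By induction on the dimension we can therefore choose integral chains $h(\sigma)$ in $A(\sigma)\cap\Sigma$ with $h(\emptyset)=o$ and $\partial h(\sigma)=\sigma-h(\partial\sigma)$. The complexes have bounded size, so the $h(\sigma)$ can be chosen of bounded $\ell^1$-norm. Thus there is a constant $c$ such that every cycle of norm at most $n$ in the augmented chain complex bounds a chain of norm at most $cn$.

The free condensed abelian group $\Z[\Sigma_a]$ is the union of the profinite sets of chains of norm at most $n$ \cite[Prop.~2.1]{Sch20}. Maps from extremally disconnected sets lift along surjections of profinite sets. So the bounded complex $\Z[\Sigma_\bullet]$ of condensed groups is exact. Finally $R\mathrm{Hom}(\Z[\Sigma_a],\Q)=C^\infty(\Sigma_a)$ by \cite[Thm.~3.2]{Sch19}, and hence $\cC_x$ is exact.
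\end{proof}

\subsection{Admissibility}\label{ssadm}
\begin{proof}[Proof of Theorem \ref{thmA}]
Propositions \ref{propparabolic} and \ref{propfundamental} give a $G$-equivariant spectral sequence of condensed spaces
\[E_1^{-a,b}=\uExt^b(\cC^a,\cE)\ \Longrightarrow\ \uExt^{b-a}(\Q_\Omega,\cE),\]
whose first page is the one in the theorem. A $G$-equivariant map of condensed spaces between coadmissible modules is continuous, hence $D(G)$-linear. It is then strict, so its kernel and cokernel as condensed spaces are its kernel and cokernel as modules. By induction, every page consists of coadmissible modules.

Thus $\uExt^i(\Q_\Omega,\cE)$ has a finite filtration whose graded pieces are Fr\'echet spaces. A section over $S$ that vanishes at every point of $S$ is therefore zero, as one sees by descending through the filtration. By Lemma \ref{lemfunctional}(1), $H^i(\Omega,\cE)$ is a Fr\'echet space and represents $\uExt^i(\Q_\Omega,\cE)$.

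Choose a countable affinoid cover of $\Omega$ that is permuted by $K$. The orbits are finite, so the terms of its \v Cech complex are products of locally analytic Banach representations of $K$. This gives a separately continuous action of $D(K)$ on $H^i(\Omega,\cE)$. Starting from the top, each step of the filtration is the kernel of a continuous $G$-equivariant surjection from the previous step onto a coadmissible module. These surjections are $D(K)$-linear by density. We conclude by Lemma \ref{lemfunctional}(2).
\end{proof}

\subsection{Multiplicities}\label{ssmult}
Let $M\in\cO_I$, and let $\pi$ be a smooth representation of finite length of the Levi factor of $P_I$. Orlik and Strauch attach to them an admissible representation $\cF^G_{P_I}(M,\pi)$, with $\cF^G_{P_I}(M,1)=\vF_I(M)'$. We use the following results. For split groups they are proved in \cite[\S\S4--5]{OS} and \cite[\S2]{Bre}, and they are extended to general groups in \cite[\S2]{AH}.

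\begin{thm}\label{thmOS}
\begin{enumerate}
\item The functor $\cF^G_{P_I}$ is exact in both arguments. If $I\subset I'$ and $M\in\cO_{I'}$, then $\cF^G_{P_I}(M,\pi)=\cF^G_{P_{I'}}(M,\Ind_{P_I}^{P_{I'}}\pi)$, where the induction is smooth.
\item Under \textup{(H)}, the representations $\cF(L,J)$ are topologically irreducible and pairwise non-isomorphic.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem \ref{thmB}]
The constituents of $C^\infty(P_{I'}/P_I,E)$ are the $v_J^{I'}$ with $I\subset J\subset I'$, each occurring once. So for a simple $L\in\cO_I$, Theorem \ref{thmOS} shows that the constituents of $\vF_I(L)'$ are the $\cF(L,J)$ with $I\subset J\subset I(L)$, each occurring once. Together with Theorem \ref{thmA}, this proves the first assertion.

Fix $L$ and $J\subset I(L)$. For a coadmissible module $N$ of finite length, put $\mathfrak m(N)=[N':\cF(L,J)]$. For $M\in\cO_I$ we have just seen that
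\begin{equation}\label{eqmult}
\mathfrak m(\vF_I(M))=\begin{cases}[M:L]&\text{if }I\subset J,\\0&\text{otherwise.}\end{cases}
\end{equation}

Let $\cC_J\subset\cC$ be the subcomplex formed by the terms with $I\subset J$. Let $\cB_J$ be the complex obtained from $\cC_J$ by replacing each $\cS(I,Y_I)$ by $\cS(\emptyset,Y_I)$. We have maps of complexes
\[\cC\longleftarrow\cC_J\longrightarrow\cB_J.\]
As in \S\ref{ssadm}, each of the three complexes gives a spectral sequence of coadmissible modules of finite length.

On the first page, the left arrow induces the projection that kills the summands with $I\not\subset J$. The right arrow induces the surjections
\[\vF_\emptyset(H^b_{Y_I}(X,\cE))\to\vF_I(H^b_{Y_I}(X,\cE))\qquad(I\subset J).\]
By (\ref{eqmult}), the kernels have $\mathfrak m=0$ in both cases. So the three spectral sequences become isomorphic modulo the Serre subcategory of modules with $\mathfrak m=0$. In particular, $\mathfrak m$ takes the same values on their $E_\infty$-terms.

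For $I\subset J$ we have $Y_I=Y_J\cap\bigcap_{\alpha\in J\setminus I}Y^\alpha$. Hence the stalk of $\cB_J$ at $x$ is the Mayer--Vietoris complex of the profinite set $\{gP_\emptyset:x\in gY_J^{\an}\}$ relative to its closed subsets $\{x\in gY^{\alpha,\an}\}$, for $\alpha\in J$. Such a complex resolves the compactly supported functions on the complement of the closed subsets. Since $\cB_J$ starts in degree $|\Delta\setminus J|$, we get
\[\cB_J\simeq\cS(\emptyset,X_J)[-|\Delta\setminus J|].\]
By Proposition \ref{propparabolic}, the third spectral sequence therefore converges in degree $i$ to $\vF_\emptyset(H^{i+|\Delta\setminus J|}_{X_J}(X,\cE))$. The filtration on it consists of closed submodules, by the argument in \S\ref{ssadm}. Thus
\[\mathfrak m(H^i(\Omega,\cE))=\mathfrak m\Bigl(\vF_\emptyset\bigl(H^{i+|\Delta\setminus J|}_{X_J}(X,\cE)\bigr)\Bigr),\]
and (\ref{eqmult}) with $I=\emptyset$ finishes the proof.
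\end{proof}

\section{Applications}\label{secapplications}
We assume (H) in this section. For $\nu\in W\mu$ put
\[J(\nu)=\{\alpha\in\Delta:\langle\nu,\omega_\alpha\rangle\leq0\}.\]
Then $X_J$ is the union of the cells $C_\nu$ with $J(\nu)=J$. The local cohomology of a vector bundle along a Bruhat cell is concentrated in the degree equal to its codimension.

\subsection{A Borel--Weil--Bott theorem}
Let $\widetilde X=\bG_E/\bB$, of dimension $d$. For a weight $\eta$, let $\cL_\eta$ be the line bundle on $\widetilde X$ whose fibre at the base point has weight $-\eta$. The irreducible homogeneous bundles on $X$ are the direct images $\cE_\eta$ of the $\cL_\eta$, for $\eta$ dominant with respect to the Levi factor of the stabilizer of the highest weight line. The higher direct images vanish.

The constituents $\cF(L,J)$ with $\dim L<\infty$ are the locally algebraic representations $L'\otimes v_J^\Delta$. We write $M(\xi)$ for the Verma module of highest weight $\xi$.

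\begin{prop}\label{propBWB}
\begin{enumerate}
\item For $J\subset I(L)$,
\begin{multline*}
\sum_i(-1)^i[H^i(\Omega,\cE_\eta)':\cF(L,J)]\\
=\sum_{w\in W,\ J(w\mu)=J}(-1)^{d-\ell(w)-|\Delta\setminus J|}\,[M(-w(\eta+\rho)-\rho):L].
\end{multline*}
\item If $\eta+\rho$ is singular, no $H^i(\Omega,\cE_\eta)'$ has a locally algebraic constituent. Otherwise let $w\in W$ be such that $-w(\eta+\rho)$ is dominant, and put $c=d-\ell(w)$ and $J=J(w\mu)$. Then $\bigoplus_iH^i(\Omega,\cE_\eta)'$ has exactly one locally algebraic constituent. It is $H^c(X,\cE_\eta)'\otimes v_J^\Delta$, and it occurs in degree $c-|\Delta\setminus J|$.
\end{enumerate}
\end{prop}
\begin{proof}
We have $H^*_{X_J}(X,\cE_\eta)=H^*_{\widetilde X_J}(\widetilde X,\cL_\eta)$, where $\widetilde X_J$ is the union of the cells $\bB w\bB/\bB$ with $J(w\mu)=J$. The local cohomology of $\cL_\eta$ along the cell of $w$ lies in degree $d-\ell(w)$ and has the character of $M(-w(\eta+\rho)-\rho)$ \cite[\S12]{Kem}. Filtering $\widetilde X_J$ by closed unions of cells, we deduce (1) from Theorem \ref{thmB}.

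A Verma module has a finite-dimensional constituent only if its highest weight is dominant, and then it has exactly one. So if $\eta+\rho$ is singular, no cell contributes such a constituent. Otherwise only the cell of $w$ does, and this constituent cannot cancel in the long exact sequences. The same argument for $\widetilde X$ itself identifies it with $H^c(X,\cE_\eta)$. Now (2) follows from Theorem \ref{thmB}.
\end{proof}

\begin{prop}\label{propcd}
Suppose that $\langle\mu,\omega_\alpha\rangle>0$ for all $\alpha\in\Delta$. Then $H^i(\Omega,\cE)=0$ for $i>\dim X-|\Delta|$ and all homogeneous $\cE$. For the canonical bundle, $H^{\dim X-|\Delta|}(\Omega,\cE)'$ has the Steinberg representation as a constituent.
\end{prop}
\begin{proof}
Write $\nu=w\mu$ with $w$ of minimal length, so that $\dim C_\nu=\ell(w)$. If $\alpha\in J(\nu)$, then $w^{-1}\omega_\alpha\neq\omega_\alpha$. A reduced word for $w$ must then contain the reflection in a simple root that restricts to $\alpha$. So $\dim C_\nu\geq|J(\nu)|$. Hence $H^b_{X_J}(X,\cE)=0$ for $b>\dim X-|J|$, and the vanishing follows from Theorem \ref{thmB}.

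For the canonical bundle, $H^{\dim X}(X,\cE)$ is the trivial representation. For reasons of degree it comes from the point $C_\mu$. Since $J(\mu)=\emptyset$, the last claim follows from Proposition \ref{propBWB}(2).
\end{proof}

\subsection{Cohomology of lattices}
Using their Koszul resolution, Kohlhaase and Schraen \cite[\S3]{KS} prove the following. If $\bG$ is split and $\Gamma\subset G$ is discrete and cocompact, then $H^a(\Gamma,\Pi')$ is finite-dimensional for every locally analytic principal series $\Pi$ and every $a$. See \cite[Thm.~1.4]{LSW} for a generalization. Theorem \ref{thmB} transfers this to period domains, although $\Gamma$ need not act properly on $\Omega$.

\begin{prop}\label{propGamma}
Let $\bG$ be split and $\Gamma\subset G$ discrete and cocompact. Then $H^a(\Gamma,H^i(\Omega,\cE))$ is finite-dimensional for all $a$ and $i$.
\end{prop}
\begin{proof}
Let $\chi$ be a smooth character of the torus. The representation $\cF^G_{P_\emptyset}(M(\xi),\chi)$ is a principal series. By exactness and induction on the highest weight within a block of $\cO_\emptyset$, the groups $H^a(\Gamma,\cF^G_{P_\emptyset}(L,\chi)')$ are finite-dimensional for all simple $L$ and all $a$.

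We show by induction on $a$ that $H^a(\Gamma,\cF(L,J)')$ is finite-dimensional for all $(L,J)$. By the theory of smooth principal series, $v_J^{I(L)}$ is a quotient of some $\Ind_{P_\emptyset}^{P_{I(L)}}\chi$ with the same constituents as $\Ind_{P_\emptyset}^{P_{I(L)}}1$. Theorem \ref{thmOS} gives an exact sequence
\[0\to\cF(L,J)'\to\cF^G_{P_\emptyset}(L,\chi)'\to N\to0,\]
where $N$ is a successive extension of modules $\cF(L,J')'$. By induction $H^{a-1}(\Gamma,N)$ is finite-dimensional, and the claim follows. We conclude by Theorem \ref{thmB}.
\end{proof}

\subsection{Examples}
\begin{example}
Let $\bG=\mathrm{GL}_n$ and let $V$ be the standard representation, so that $\Omega$ is Drinfeld's space. The non-empty $X_J$ are the cells $\bbP^{j-1}\setminus\bbP^{j-2}$, with $J=\{\alpha_1,\dots,\alpha_{j-1}\}$ and $1\leq j\leq n$. The codimension of this cell is $n-j=|\Delta\setminus J|$. So all constituents lie in degree $0$, as they must on a Stein space.

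For $n=2$ and the canonical bundle, the local cohomology at the closed point has the constituents of $M(0)$, and the open cell contributes nothing. We recover the two constituents of the locally analytic Steinberg representation, in agreement with Morita's duality.
\end{example}

\begin{example}
Let $\bG=\mathrm{SO}_{2m+1}$ be split, with $m\geq2$, and let $V$ be the standard representation. Then $X$ is a quadric of dimension $2m-1$, and $\Omega$ is the complement of the rational isotropic subspaces. The variety $Y^{\alpha_j}$ is an isotropic $\bbP^{j-1}$. For $J_j=\{\alpha_1,\dots,\alpha_{j-1}\}$ with $1\leq j\leq m$, we have $X_{J_j}=\bbP^{j-1}\setminus\bbP^{j-2}$. The only other non-empty stratum is $X_\Delta$.

Take $\cE=\cO_X$. By the Beilinson--Bernstein theorem, $L_j=H^{2m-j}_{\bbP^{j-1}}(X,\cO_X)$ is simple, and $I(L_j)=\Delta\setminus\{\alpha_j\}$. The constituents of $H^{2m-j}_{X_{J_j}}(X,\cO_X)$ are $L_j$ and, if $j>1$, also $L_{j-1}$. The second does not contribute, since $J_j\not\subset I(L_{j-1})$. The first contributes in degree $(2m-j)-(m-j+1)=m-1$.

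Therefore $H^0(\Omega,\cO)=E$, and $H^{m-1}(\Omega,\cO)'$ has length $m$, with constituents $\cF(L_j,J_j)$ for $1\leq j\leq m$. All other cohomology groups of $\cO$ vanish.
\end{example}

\begin{thebibliography}{CDHN21}

\bibitem[AH23]{AH} N.~Abe and F.~Herzig, \emph{On the irreducibility of $p$-adic Banach principal series of $p$-adic reductive groups}, arXiv:2303.13287.

\bibitem[Ard21]{Ard} K.~Ardakov, \emph{Equivariant $\cD$-modules on rigid analytic spaces}, Ast\'erisque 423 (2021).

\bibitem[ABW21]{ABW} K.~Ardakov, A.~Bode and S.~Wadsley, \emph{$\widehat{\cD}$-modules on rigid analytic spaces III: weak holonomicity and operations}, Compos. Math. 157 (2021).

\bibitem[AS]{AS} K.~Ardakov and T.~Schmidt, \emph{Irreducibility results for equivariant $\cD$-modules on rigid analytic spaces}, preprint.

\bibitem[AW23]{AW} K.~Ardakov and S.~Wadsley, \emph{Global sections of equivariant line bundles on the $p$-adic upper half plane}, arXiv:2312.12395.

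\bibitem[BB21]{BB} T.~Bitoun and A.~Bode, \emph{Extending meromorphic connections to coadmissible $\widehat{\cD}$-modules}, J. reine angew. Math. 778 (2021).

\bibitem[Bre16]{Bre} C.~Breuil, \emph{Vers le socle localement analytique pour $\mathrm{GL}_n$, I}, Ann. Inst. Fourier 66 (2016).

\bibitem[Cla66]{Cla} D.~Clark, \emph{A note on the $p$-adic convergence of solutions of linear differential equations}, Proc. Amer. Math. Soc. 17 (1966).

\bibitem[CDHN21]{CDHN} P.~Colmez, G.~Dospinescu, J.~Hauseux and W.~Nizio\l, \emph{$p$-adic \'etale cohomology of period domains}, Math. Ann. 381 (2021).

\bibitem[DOR10]{DOR} J.-F.~Dat, S.~Orlik and M.~Rapoport, \emph{Period domains over finite and $p$-adic fields}, Cambridge Tracts in Math. 183, 2010.

\bibitem[DLB17]{DLB} G.~Dospinescu and A.-C.~Le Bras, \emph{Rev\^etements du demi-plan de Drinfeld et correspondance de Langlands $p$-adique}, Ann. of Math. 186 (2017).

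\bibitem[HTT08]{HTT} R.~Hotta, K.~Takeuchi and T.~Tanisaki, \emph{$D$-modules, perverse sheaves, and representation theory}, Progr. Math. 236, 2008.

\bibitem[Kem78]{Kem} G.~Kempf, \emph{The Grothendieck--Cousin complex of an induced representation}, Adv. Math. 29 (1978).

\bibitem[KS12]{KS} J.~Kohlhaase and B.~Schraen, \emph{Homological vanishing theorems for locally analytic representations}, Math. Ann. 353 (2012).

\bibitem[LSW26]{LSW} Z.~Li, B.~Su and Z.~Wu, \emph{Bernstein--Zelevinsky duality for equivariant vector bundles on Drinfeld spaces}, arXiv:2611.23831.

\bibitem[Lin23]{Lin} G.~Linden, \emph{Equivariant vector bundles on the Drinfeld upper half space over a local field of positive characteristic}, arXiv:2304.03166.

\bibitem[Orl05]{Or05} S.~Orlik, \emph{The cohomology of period domains for reductive groups over local fields}, Invent. Math. 162 (2005).

\bibitem[Orl08]{Or08} S.~Orlik, \emph{Equivariant vector bundles on Drinfeld's upper half space}, Invent. Math. 172 (2008).

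\bibitem[OS15]{OS} S.~Orlik and M.~Strauch, \emph{On Jordan--H\"older series of some locally analytic representations}, J. Amer. Math. Soc. 28 (2015).\bibitem[PV92]{PV} M.~van der Put and H.~Voskuil, \emph{Symmetric spaces associated to split algebraic groups over a local field}, J. reine angew. Math. 433 (1992).

\bibitem[RZ96]{RZ} M.~Rapoport and Th.~Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Stud. 141, 1996.

\bibitem[ST02a]{STa} P.~Schneider and J.~Teitelbaum, \emph{Locally analytic distributions and $p$-adic representation theory, with applications to $\mathrm{GL}_2$}, J. Amer. Math. Soc. 15 (2002).

\bibitem[ST02b]{STb} P.~Schneider and J.~Teitelbaum, \emph{$p$-adic boundary values}, Ast\'erisque 278 (2002).

\bibitem[ST03]{ST03} P.~Schneider and J.~Teitelbaum, \emph{Algebras of $p$-adic distributions and admissible representations}, Invent. Math. 153 (2003).

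\bibitem[Sch19]{Sch19} P.~Scholze, \emph{Lectures on condensed mathematics}, 2019.

\bibitem[Sch20]{Sch20} P.~Scholze, \emph{Lectures on analytic geometry}, 2020.

\bibitem[Spe]{Spe} C.~Spenke, doctoral thesis on the cohomology of line bundles on $p$-adic period domains, Bergische Universit\"at Wuppertal.

\bibitem[SW25]{SW} M.~Strauch and Z.~Wu, \emph{Bernstein--Zelevinsky duality for locally analytic principal series representations}, arXiv preprint, January 2025.

\bibitem[Tot96]{Tot} B.~Totaro, \emph{Tensor products in $p$-adic Hodge theory}, Duke Math. J. 83 (1996).

\end{thebibliography}

\end{document}
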